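\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathrm H}
\newcommand{\mm}{\mathfrak m}
\newenvironment{stat}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newenvironment{defn}[1]{\par\medskip\noindent\textsc{#1.}\ }{\par\medskip}

\title[Smooth varieties with few equations]
{Smooth varieties with few equations\\ and the sharpness of Faltings' criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14M10, 14M07, 14G17, 13C40, 13C14}
\keywords{Complete intersection, quasi-complete intersection, number of
equations, Frobenius, Koszul complex, matrix factorization}

\begin{document}

\begin{abstract}
By a theorem of Faltings, a smooth subvariety of $\PP^N$ which is cut out as a
scheme by at most $N/2$ equations is a complete intersection. We show that, in
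every positive characteristic, this bound is optimal to within one equation: for
all $N\ge5$ there are smooth varieties cut out by $\lfloor N/2\rfloor+2$
equations which are not complete intersections. For $N\equiv3\pmod4$ this is
exactly the least possible number. In characteristic zero we construct, for every
$n\ge2$, a smooth $n$-fold in $\PP^{4n-1}$ which is cut out by $3n$ quadrics and
is not a complete intersection. Among quasi-complete intersections of quadrics,
these examples are optimal up to an additive constant.
\end{abstract}

\maketitle

\section*{Introduction}

A smooth subvariety $Y$ of $\PP^N$ can always be cut out, as a scheme, by $N+1$
equations. If considerably fewer suffice, then $Y$ is a complete intersection.
Faltings \cite{Fa} proved this when the number $s$ of equations satisfies
$$
s\le N/2,
$$
and Netsvetaev \cite{Ne} obtained a refinement for complex varieties of dimension
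$n$ with $s\le n+1$. These criteria are among the main known cases of
Hartshorne's conjecture on complete intersections \cite{Ha}. They leave open
whether $N/2$ is of the right size. In all earlier examples known to us of smooth
varieties that are not complete intersections, the difference $N-s$ is bounded.
Such examples are compatible even with a criterion of the form
$s\le N-\mathrm{const}$.

We settle this problem in every positive characteristic. By our main result,
Theorem 3.4 below, the least number of equations of a smooth variety in $\PP^N$,
$N\ge5$, which is not a complete intersection is $\lfloor N/2\rfloor+1$ or
$\lfloor N/2\rfloor+2$, and it is the latter when $N\equiv3\pmod 4$. The examples
are \emph{quasi-complete intersections}, that is, the number of their equations
exceeds their codimension $c$ by one. For these the answer is exact: given
$n\ge4$, a smooth $n$-dimensional quasi-complete intersection of codimension $c$
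which is not a complete intersection exists if and only if $c\ge n+1$.

The construction starts from a solution of the quadratic equation
$$
f_1g_1+\dots+f_sg_s=0
$$
in forms $f_i,g_i$ without a common zero in $\PP^N$. Alternating matrices $A$ act
on such solutions by $g\mapsto g+Af$. We show in Theorem 2.1 that, under a
condition on the degrees, the $s$ forms $g+Af$ cut out, for general $A$, a smooth
variety of codimension $s-1$ which is not a complete intersection. It then remains
to find solutions in many more than $s$ variables. In positive characteristic the
Frobenius map yields solutions in $2s-2$ variables.

In characteristic zero we have solutions in $4s/3$ variables. They give smooth
varieties cut out by $\lceil3(N+1)/4\rceil$ quadrics which are not complete
intersections (Theorem 2.3). Thus no criterion of the form $s\le\lambda N$ with
$\lambda>3/4$ holds for large $N$. Theorem 4.1 shows that the constant $3/4$
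cannot be lowered by means of quasi-complete intersections of quadrics. We do
\emph{not} determine the best constant for arbitrary equations in characteristic
zero; it lies between $1/2$ and $3/4$. An application to matrix factorizations is
given in Section 5.

Several ingredients have a history. The Frobenius map was used to produce vector
bundles of low rank on $\PP^4$ and $\PP^5$ by Tango \cite{Ta} and by Mohan Kumar,
Peterson and Rao \cite{KPR}. Raising the terms of a polynomial identity to the
$p$-th power, as in Theorem 2.2, is a device of the kind used there. The building
block in characteristic zero is a quadratic morphism from $\PP^3$ to the
four-dimensional quadric; such morphisms are familiar from the null correlation
bundle. The surfaces in Theorem 2.3 have the numerical invariants of Barth's
abelian surfaces cut out by six quadrics in $\PP^7$ \cite{Ba2}. The criterion in
Theorem 3.1 is that of Faltings and Netsvetaev, and its proof rests on Barth's
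theorem \cite{Ba1} as proved by Hartshorne \cite{Ha}. We claim no novelty for it,
and include a proof because we need the precise bounds in every characteristic.

\section{Equations and isotropic pairs}

Until Section 5, the ground field $k$ is algebraically closed. We write
$\PP=\PP^N$, and $R=\bigoplus R_j$ for its homogeneous coordinate ring. A
\emph{variety} is irreducible, reduced, closed in $\PP$, and of positive dimension
and codimension. Cohomology without specified coefficients is $\ell$-adic
cohomology with coefficients in $\mathbf Q_\ell$, where
$\ell\ne\operatorname{char}k$. Tate twists are suppressed, and $h$ denotes the
hyperplane class.

\begin{defn}{Definition 1.1}
A variety $Y$ of codimension $c$ is \emph{cut out by} forms $F_1,\dots,F_s$ if
these generate its ideal sheaf. It is a \emph{complete intersection} if it is cut
out by $c$ forms, and a \emph{quasi-complete intersection} if it is cut out by
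$c+1$ forms. We denote by $\sigma_k(N)$ the least $s$ such that some smooth
variety in $\PP^N$ is cut out by $s$ forms and is not a complete intersection.
\end{defn}

We recall some standard facts.

\begin{stat}{Lemma 1.2}
Let $Z\subset\PP$ be the zero set of $s$ forms of positive degree. Then
$\HH^i(\PP)\to\HH^i(Z)$ is an isomorphism for $i<N-s$. Over $\mathbf C$ the same
holds for integral cohomology. In particular, $Z$ is non-empty and connected when
$s<N$.
\end{stat}

\begin{proof}
The complement $U$ of $Z$ is a union of $s$ affine open sets with affine
intersections. By the vanishing theorem for affine varieties and the
Mayer--Vietoris spectral sequence, $\HH^i(U)=0$ for $i\ge N+s$; over $\mathbf C$
the same is true of integral homology. By Poincar\'e duality $\HH^i_c(U)=0$ for
$i\le N-s$. Now apply the exact sequence of the pair $(\PP,Z)$.
\end{proof}

\begin{defn}{1.3. The excess bundle}
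Let $Y$ be a smooth variety of dimension $n$ and codimension $c$, cut out by forms
$F_1,\dots,F_s$ of positive degrees $d_1,\dots,d_s$. Put
$E=\bigoplus\OO_\PP(d_i)$ and $\delta=s-c$. The differential of the section
$F=(F_i)$ of $E$ embeds the normal bundle $\NN$ of $Y$ into $E|_Y$. This gives an
exact sequence of vector bundles
\begin{equation}
0\longrightarrow\NN\longrightarrow E|_Y\longrightarrow B\longrightarrow0,
\qquad\operatorname{rank}B=\delta.\tag{1.3.1}
\end{equation}
Let $\iota$ be the inclusion of $Y$ in $\PP$. For every algebraic class $\alpha$
on $Y$, the self-intersection formula gives
\begin{equation}
c_c(\NN)=\deg(Y)\,h^c,\qquad
\iota^*\iota_*\alpha=\deg(Y)\,h^c\alpha.\tag{1.3.2}
\end{equation}
When $s\le N$, the excess intersection formula $c_s(E)=\iota_*c_\delta(B)$ gives
\begin{equation}
d_1\cdots d_s=\int_Y c_\delta(B)\,h^{n-\delta}.\tag{1.3.3}
\end{equation}
See \cite[\S6.3 and \S14.1]{Fu}. We shall also use that, if a section of a vector
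bundle on $Y$ has a non-empty zero scheme of the expected codimension, then the
top Chern class has positive degree \cite[Proposition 14.1]{Fu}.
\end{defn}

\begin{stat}{Lemma 1.4}
In the situation of {\rm 1.3}, let $E_0$ be a direct sum of $c$ line bundles of
positive degree on $\PP$. If there is a homomorphism $\rho\colon E\to E_0$ such
that the composite $\NN\to E_0|_Y$ is an isomorphism, then $Y$ is a complete
intersection.
\end{stat}

\begin{proof}
The $c$ components of $\rho(F)$ generate the conormal bundle of $Y$. Hence their
zero scheme agrees with $Y$ in a neighbourhood of $Y$. Since $c<N$, this scheme is
connected by Lemma 1.2, and so it equals $Y$.
\end{proof}

We now introduce the data for the construction.

\begin{defn}{Definition 1.5}
An \emph{isotropic pair} on $\PP$ of \emph{length} $s$, \emph{weight} $D$ and
\emph{type} $(a_1,\dots,a_s)$, where $0<a_i<D$, consists of forms
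$f_i\in R_{a_i}$ and $g_i\in R_{D-a_i}$, $1\le i\le s$, such that
\begin{equation}
f_1g_1+\dots+f_sg_s=0\tag{1.5.1}
\end{equation}
and such that these $2s$ forms have no common zero in $\PP$. Some of the forms may
be zero.
\end{defn}

Let $\mathcal A$ be the vector space of alternating $s\times s$ matrices $A$ with
$A_{ij}\in R_{D-a_i-a_j}$. Here \emph{alternating} means $A_{ij}=-A_{ji}$ and
$A_{ii}=0$. For $A\in\mathcal A$ put
\begin{equation}
g_i^A=g_i+\sum_jA_{ij}f_j.\tag{1.5.2}
\end{equation}
Then $(f,g^A)$ is again an isotropic pair. Indeed $\sum_{i,j}A_{ij}f_if_j=0$, and
the two pairs generate the same ideal.

\section{The construction}

\begin{stat}{Theorem 2.1}
Let $(f,g)$ be an isotropic pair on $\PP^N$ of length $s$, where $2\le s<N$, of
weight $D$ and of type $(a_i)$. Suppose that one of the following holds:

{\rm(i)} $a_i+a_j<D$ for all $i\ne j$;

{\rm(ii)} $\operatorname{char}k=0$ and $a_i+a_j\le D$ for all $i\ne j$.

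\noindent
Then, for general $A\in\mathcal A$, the forms $g_1^A,\dots,g_s^A$ cut out a smooth
variety $Y$ of codimension $s-1$ which is not a complete intersection.
\end{stat}

The zero scheme of the original forms $g_i$ may well be non-reduced, and in
Theorem 2.2 it typically is. The strict inequality in (i) is what allows us to
pass to a smooth scheme in positive characteristic.

\begin{proof}
Write $Y_A$ for the zero scheme of $g_1^A,\dots,g_s^A$, and $U_l$ for the open set
where $f_l\ne0$. Since $(f,g^A)$ is an isotropic pair, the $U_l$ cover $Y_A$. By
(1.5.1), the scheme $Y_A\cap U_l$ is defined in $U_l$ by the $s-1$ forms $g_i^A$
with $i\ne l$.

\emph{Smoothness.} Fix $l$ and a point $y\in U_l$, and trivialize $\OO(1)$ near
$y$. The entries $A_{il}$ with $i\ne l$ can be varied independently of each other
and of the entries outside the $l$-th row and column. Among the forms $g_j^A$ with
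$j\ne l$, the entry $A_{il}$ occurs only in $g_i^A$. There it contributes
$A_{il}f_l$, and $f_l$ is a unit at $y$.

In case (i) the entries have positive degree. The forms of any given positive
degree map onto $\OO_y/\mm_y^2$. Hence the affine linear map
$$
\mathcal A\longrightarrow(\OO_y/\mm_y^2)^{s-1},\qquad
A\longmapsto(g_i^A)_{i\ne l},
$$
is surjective. In the target, the tuples with zero values and linearly dependent
differentials form a closed set of codimension
$$
(s-1)+(N-s+2)=N+1.
$$
Thus the pairs $(A,y)\in\mathcal A\times U_l$ for which this occurs form a set of
dimension less than $\dim\mathcal A$. For general $A$, the scheme $Y_A\cap U_l$ is
therefore empty or smooth of pure codimension $s-1$.

In case (ii) the affine linear map $A\mapsto(g_i^A(y))_{i\ne l}\in k^{s-1}$ is
still surjective. Hence the scheme of pairs $(A,y)$ with $y\in Y_A\cap U_l$ is an
affine bundle over $U_l$, smooth of codimension $s-1$ in $\mathcal A\times U_l$.
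Generic smoothness, applied to its projection to $\mathcal A$, yields the same
conclusion.

Choose $A$ general for all $l$, and put $Y=Y_A$. By Lemma 1.2, $Y$ is non-empty
and connected. So $Y$ is a smooth variety, of dimension $N-s+1\ge2$.

\emph{The conormal bundle.} The forms $g_i^A$ define a surjection from
$\bigoplus\OO_Y(a_i-D)$ onto $\NN^*$ whose kernel is a line bundle. The vector
$f=(f_i)$ vanishes nowhere on $Y$, and it lies in this kernel by (1.5.1). Hence
the sequence
\begin{equation}
0\longrightarrow\OO_Y(-D)\xrightarrow{\ f\ }\bigoplus_{i=1}^s\OO_Y(a_i-D)
\longrightarrow\NN^*\longrightarrow0\tag{2.1.1}
\end{equation}
is exact.

Suppose that $Y$ is a complete intersection. Then $\NN^*$ is a direct sum of line
bundles $\OO_Y(j)$ and, since $\dim Y\ge2$, we have $\HH^1(\OO_Y(j))=0$ for all
$j$. Hence (2.1.1) splits. But the components of a retraction onto $\OO_Y(-D)$ are
sections of the bundles $\OO_Y(-a_i)$, and these sections vanish because $a_i>0$.
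This is a contradiction.
\end{proof}

By (2.1.1) the excess bundle of $Y$ is $\OO_Y(D)$. Formula (1.3.3) and adjunction
now give the following.

\begin{stat}{Addendum 2.1.2}
The variety $Y$ has degree $\frac1D\prod_i(D-a_i)$, and its canonical bundle is
$\OO_Y(e)$ with $e=\sum_i(D-a_i)-D-N-1$.
\end{stat}

We apply the construction to two isotropic pairs.

\begin{stat}{Theorem 2.2}
Let $\operatorname{char}k=p>0$. For all $n\ge2$ and $c\ge n+1$ there is a smooth
variety of dimension $n$ in $\PP^{n+c}$ which is cut out by $c$ forms of degree
$2p$ and one form of degree $3p-3$, and which is not a complete intersection.
\end{stat}

\begin{proof}
Put $m=n+1$ and $q=c-n-1$. Name the $n+c+1=2m+q$ coordinates
$x_1,\dots,x_m$, $z_1,\dots,z_m$, $t_1,\dots,t_q$. Let
$\varphi=x_1z_1^2+\dots+x_mz_m^2$, and put
\begin{equation}
\begin{aligned}
f&=(x_1^p,\dots,x_m^p,\ t_1^p,\dots,t_q^p,\ \varphi),\\
g&=(z_1^{2p},\dots,z_m^{2p},\ 0,\dots,0,\ -\varphi^{p-1}).
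\end{aligned}\tag{2.2.1}
\end{equation}
Then
$$
\sum f_ig_i=\sum x_i^pz_i^{2p}-\varphi^p=0.
$$
A power of every coordinate occurs among the entries, so there is no common zero.
Thus (2.2.1) is an isotropic pair of length $m+q+1=c+1<n+c$, weight $3p$ and type
$(p,\dots,p,3)$. For every prime $p$ we have $2p<3p$ and $p+3<3p$. Hence case (i)
of Theorem 2.1 applies.
\end{proof}

For example, in characteristic $2$ we obtain smooth $n$-folds in $\PP^{2n+1}$, cut
out by $n+1$ quartics and one cubic, which are not complete intersections.

\begin{stat}{Theorem 2.3}
Let $\operatorname{char}k=0$. For all $n\ge2$ and $c\ge3n-1$ there is a smooth
variety of dimension $n$ in $\PP^{n+c}$ which is cut out by $c+1$ quadrics and is
not a complete intersection. In particular,
$$
\sigma_k(N)\le\lceil3(N+1)/4\rceil\qquad\text{for }N\ge7.
$$
\end{stat}

\begin{proof}
In four variables $x_1,x_2,y_1,y_2$, the quadrics
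\begin{equation}
f=(x_1^2,\ x_2^2,\ x_1y_1+x_2y_2),\qquad
g=(y_1^2,\ -y_2^2,\ x_2y_2-x_1y_1)\tag{2.3.1}
\end{equation}
satisfy (1.5.1). Concatenate $n$ copies of (2.3.1) in disjoint sets of variables.
For each of $q=c+1-3n$ further variables $t$, append the entry $t^2$ to $f$ and
the entry $0$ to $g$. Up to sign, the square of every variable occurs among the
entries. We obtain an isotropic pair in $4n+q=n+c+1$ variables, of length
$3n+q=c+1$, weight $4$ and type $(2,\dots,2)$. Case (ii) of Theorem 2.1 applies.
For the last assertion take $n=\lfloor(N+1)/4\rfloor$ and $c=N-n$.
\end{proof}

For $c=3n-1$, Addendum 2.1.2 shows that $Y\subset\PP^{4n-1}$ has degree $2^{3n-2}$
and canonical bundle $\OO_Y(2n-4)$. When $n=2$ this is a surface of degree $16$ in
$\PP^7$ with trivial canonical bundle, cut out by six quadrics; cf.\ \cite{Ba2}.

\section{The criterion and its sharpness}

In this section $k$ has arbitrary characteristic unless stated otherwise.

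\begin{stat}{Theorem 3.1 {\rm(Faltings \cite{Fa}, Netsvetaev \cite{Ne})}}
Let $Y$ be a smooth variety of dimension $n$ and codimension $c$, cut out by
$s=c+\delta$ forms. Suppose that $s\le n+1$, and that $n>3\delta$ or $n\ge3c-2$.
Then $Y$ is a complete intersection.
\end{stat}

The proof determines the Chern classes in (1.3.1) and then uses the following
splitting lemma.

\begin{stat}{Lemma 3.2}
Let $Y$ be a smooth variety of dimension $n$, let
$E=\bigoplus_{i=1}^s\OO_\PP(d_i)$ with $s\le n+1$, and let
$0\to M\to E|_Y\to B\to0$ be an exact sequence of vector bundles. Suppose that,
for some set $J$ of $\operatorname{rank}B$ indices,
$$
c(B)=\prod_{i\in J}(1+d_ih),\qquad c(M)=\prod_{i\notin J}(1+d_ih).
$$
Then there is a homomorphism $\rho\colon E\to E_0=\bigoplus_{i\notin J}\OO_\PP(d_i)$
such that the composite $M\to E_0|_Y$ is an isomorphism.
\end{stat}

\begin{proof}
We use induction on $s$. Let $a$ and $b$ be the ranks of $M$ and $B$. The cases
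$a=0$ and $b=0$ are trivial, so we may assume $1\le a,b\le n$. Let $d$ be the
least of the $d_i$. Renumber so that $d_s=d$, choosing $s\in J$ if this is
possible. Write $E=E'\oplus\OO(d)$.

Suppose first that $s\in J$. Then $c_b(B(-d))=\prod_{i\in J}(d_i-d)\,h^b=0$. The
global sections of $E(-d)$ on $\PP$ generate $B(-d)$. By a dimension count, a
general such section $v$ induces a section of $B(-d)$ whose zero scheme is empty
or of codimension $b$. It must be empty, since the top Chern class is zero. The
last component of $v$ is a non-zero constant, so that $E/v\OO(d)\cong E'$. We
obtain an exact sequence of vector bundles
$$
0\longrightarrow M\longrightarrow E'|_Y\longrightarrow B/v\OO_Y(d)\longrightarrow0.
$$
The induction hypothesis applies to it, with the set $J\setminus\{s\}$. We compose
the resulting homomorphism with $E\to E/v\OO(d)$.

Suppose now that $s\notin J$, so that $d_i>d$ for all $i\in J$. Let $Z$ be the
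zero set of the projection $\pi\colon M\to\OO_Y(d)$. We claim that $Z$ is empty.
The map $\pi$ is a section of $M^*(d)$, and
$c_a(M^*(d))=\prod_{i\notin J}(d-d_i)\,h^a=0$. So if $Z$ is non-empty, it has a
component of dimension at least $n-a+1\ge b$. Choose an integral closed subscheme
$W\subset Z$ of dimension $b$. On $W$ the projection $E\to\OO(d)$ factors through
$B$. Hence $B(-d)|_W$ has a trivial quotient line bundle, and its top Chern class
vanishes. But the degree of this class is $\deg(W)\prod_{i\in J}(d_i-d)>0$. This
proves the claim.

Thus $\pi$ is surjective, and $0\to\ker\pi\to E'|_Y\to B\to0$ is an exact sequence
of vector bundles. The induction hypothesis, with the same set $J$, provides a
homomorphism $\rho'$ on $E'$. By the five lemma,
$\rho=\rho'\oplus\mathrm{id}_{\OO(d)}$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem 3.1]
We use the notation of 1.3. We may assume $\delta\ge1$; then $c\le n$ and
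$\delta\le n$. We first show that the total Chern classes $c(\NN)$ and $c(B)$ are
polynomials in $h$. Their product is $\prod(1+d_ih)$, so it suffices to treat one
of them.

If $n>3\delta$, then $2\delta<n-\delta=N-s$. By Lemma 1.2, each $c_j(B)$ is a
multiple of $h^j$.

If $n\ge3c-2$, let $j\le c-1$, so that $c\le n-2j$. By (1.3.2), the class
$h^cc_j(\NN)$ is restricted from $\PP$, and so it is a multiple of $h^{c+j}$. By
the hard Lefschetz theorem \cite[4.1.1]{De}, multiplication by $h^c$ is injective
on $\HH^{2j}(Y)$. Hence $c_j(\NN)$ is a multiple of $h^j$. For $j=c$ this is the
first formula in (1.3.2).

We may therefore write $c(\NN)=\nu(h)$ and $c(B)=\beta(h)$, with polynomials
$$
\nu(T)=\sum_{j=0}^c\nu_jT^j,\qquad\beta(T)=\sum_{j=0}^\delta\beta_jT^j
$$
over $\mathbf Q_\ell$. We claim that
\begin{equation}
\nu(T)\beta(T)=\prod_{i=1}^s(1+d_iT).\tag{3.1.1}
\end{equation}
The two sides agree modulo $T^{n+1}$ and have degree at most $s\le n+1$. It
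remains to compare the coefficients of $T^s$. Since $s\le n+1\le N$, formulas
(1.3.2) and (1.3.3) give $\nu_c\beta_\delta=\deg(Y)\beta_\delta=d_1\cdots d_s$, as
required.

By unique factorization in (3.1.1), we have $\beta(T)=\prod_{i\in J}(1+d_iT)$ for
a set $J$ of $\delta$ indices, and $\nu(T)$ is the product of the remaining
factors. Lemmas 3.2 and 1.4 complete the proof.
\end{proof}

\begin{stat}{Corollary 3.3}
If a smooth variety in $\PP^N$ is cut out by $s$ forms and is not a complete
intersection, then $2s\ge N+1$. Equality is possible only when $N\equiv1\pmod4$.
\end{stat}

\begin{proof}
We have $s\ge c+1$. If $s\ge n+2$, then $2s\ge N+3$. Otherwise Theorem 3.1 gives
$n\le3\delta$ and $n\le3c-3$, that is, $N\le3\delta+c$ and $N+3\le4c$. Hence
$$
6s=2(3\delta+c)+4c\ge3N+3,
$$
and equality forces $N+3=4c$.
\end{proof}

We can now compare the criterion with the examples.

\begin{stat}{Theorem 3.4}
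Let $k$ be an algebraically closed field of positive characteristic.

{\rm(i)} For every $N\ge5$,
$$
\lfloor N/2\rfloor+1\le\sigma_k(N)\le\lfloor N/2\rfloor+2.
$$
If moreover $N\equiv3\pmod4$, then $\sigma_k(N)=(N+3)/2$.

{\rm(ii)} Let $n\ge4$. A smooth quasi-complete intersection of dimension $n$ and
codimension $c$ which is not a complete intersection exists if and only if
$c\ge n+1$.
\end{stat}

\begin{proof}
For the upper bound in (i), apply Theorem 2.2 with $n=\lfloor(N-1)/2\rfloor\ge2$
and $c=N-n$. Then $c\ge n+1$ and $c+1=\lfloor N/2\rfloor+2$. The lower bounds are
Corollary 3.3.

In (ii), existence for $c\ge n+1$ is Theorem 2.2. For $c\le n$ we have
$s=c+1\le n+1$ and $n>3=3\delta$, so Theorem 3.1 applies.
\end{proof}

\begin{defn}{Remark}
The lower value in (i) does occur. The Segre threefold in $\PP^5$ is cut out by
three quadrics, and the Grassmannian of lines in $\PP^4$ is cut out by five
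quadrics in $\PP^9$. We do not decide between the two values for the other
$N\not\equiv3\pmod4$. Statement (ii) shows that, in positive characteristic, the
hypothesis $s\le n+1$ of Theorem 3.1 cannot be weakened to $s\le n+2$ for any
$n\ge4$.
\end{defn}

\section{Quadrics in characteristic zero}

For a quasi-complete intersection of dimension $n\ge4$, Theorem 3.1 covers the
range $c\le n$. When the equations are quadrics, Kodaira's vanishing theorem
extends this range almost to the value $c=3n-1$ at which the examples of Theorem
2.3 begin.

\begin{stat}{Theorem 4.1}
Let $\operatorname{char}k=0$. Let $Y$ be a smooth variety of dimension $n\ge4$ and
codimension $c$ which is cut out by $c+1$ quadrics. If $c\le3n-6$, then $Y$ is a
complete intersection.
\end{stat}

\begin{proof}
We may assume $k=\mathbf C$. Suppose that $Y$ is not a complete intersection. Put
$s=c+1$, so that $N-s=n-1\ge3$. By Lemma 1.2 we have $\HH^1(Y,\mathbf Z)=0$ and
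$\HH^2(Y,\mathbf Z)=\mathbf Zh$. Hence $\OO_Y(1)$ generates the Picard group, and
(1.3.1) takes the form
$$
0\longrightarrow\NN\longrightarrow\OO_Y(2)^s\longrightarrow\OO_Y(D)\longrightarrow0
$$
with an integer $D\ge2$. If $D=2$, the surjection is given by a constant vector,
and $\NN$ projects isomorphically onto a sum of $c$ of the summands. Lemma 1.4
excludes this. By (1.3.3), $D$ divides $2^s$. Therefore
\begin{equation}
D\ge4,\qquad\omega_Y=\OO_Y(e),\quad e=2s-D-N-1=s-n-D.\tag{4.1.1}
\end{equation}

Let $I\subset R$ be the ideal generated by the quadrics. Let $\mathcal K$ be their
Koszul complex of sheaves on $\PP$, placed in degrees $-s,\dots,0$. Locally along
$Y$, some $c$ of the quadrics form a regular sequence and the remaining one lies
in their ideal. Hence the only cohomology sheaves of $\mathcal K$ are $\OO_Y$ in
degree $0$ and $B^*=\OO_Y(-D)$ in degree $-1$. For every $j$ we obtain an exact
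sequence
\begin{multline}
\HH^{i+1}(\OO_Y(j-D))\longrightarrow\mathbb H^i(\mathcal K(j))
\longrightarrow\HH^i(\OO_Y(j))\\
\xrightarrow{\ \partial\ }\HH^{i+2}(\OO_Y(j-D))
\longrightarrow\mathbb H^{i+1}(\mathcal K(j)).\tag{4.1.2}
\end{multline}
The terms of $\mathcal K(j)$ have cohomology only in degrees $0$ and $N$. The
former contributes to hypercohomology in degrees at most $0$, and the latter in
degrees at least $N-s=n-1$. Hence
$$
\mathbb H^0(\mathcal K(j))=(R/I)_j,\qquad
\mathbb H^i(\mathcal K(j))=0\quad(1\le i\le n-2).
$$
In particular $\partial$ is an isomorphism for $1\le i\le n-3$.

Suppose that $\HH^i(\OO_Y(j))=0$ for all $j$ and all $1\le i\le n-1$. Then (4.1.2)
with $i=0$ gives $R/I=\bigoplus_j\HH^0(\OO_Y(j))$. This ring is Cohen--Macaulay,
and it is Gorenstein since $\omega_Y=\OO_Y(e)$. By Kunz's theorem \cite{Ku}, an
ideal of height $c$ in a regular local ring with Gorenstein quotient is never
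minimally generated by $c+1$ elements. So $I$ is generated by $c$ forms, contrary
to our assumption.

Thus one of these cohomology groups is non-zero. Moving in both directions along
the isomorphisms $\partial$, we find $i_0\in\{1,2\}$, an index
$i_1\in\{n-2,n-1\}$ of the same parity, and an integer $j$ such that
$$
\HH^{i_0}(\OO_Y(j))\ne0,\qquad
\HH^{i_1}\bigl(\OO_Y(j-\tfrac12(i_1-i_0)D)\bigr)\ne0.
$$
By Kodaira's vanishing theorem, the first statement implies $j\le e$, and the
second implies $j\ge\frac12(i_1-i_0)D\ge\frac12(n-4)D$. With (4.1.1) this gives
$$
s\ge n+\tfrac12(n-2)D\ge3n-4.
$$
Hence $c\ge3n-5$, against the hypothesis.
\end{proof}

For $n\ge4$, the least codimension of a smooth complex $n$-dimensional
quasi-complete intersection of quadrics which is not a complete intersection thus
lies between $3n-5$ and $3n-1$.

\section{Deformations of an isotropic pair}

An isotropic pair can be deformed, over the ring of formal power series, so that
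the right hand side of (1.5.1) becomes any prescribed series of high order. The
recursion below is a simple case of Tougeron's implicit function theorem
\cite{To}. Let $k$ be any field, let $S=k[[t_1,\dots,t_r]]$, and let $\mm$ be its
maximal ideal. A \emph{reduced matrix factorization} of $w\in S$ is a pair of
square matrices with entries in $\mm$ whose product, in either order, is $w$ times
the identity.

\begin{stat}{Theorem 5.1}
Let $r\ge4$ and $s=\lceil3r/4\rceil$. Every $w\in\mm^{r+1}$ can be written as
$w=u_1v_1+\dots+u_sv_s$ with $u_i,v_i\in\mm^2$. Consequently $w$ has a reduced
matrix factorization of size $2^{s-1}$.
\end{stat}

\begin{proof}
Let $(f,g)$ be the pair from the proof of Theorem 2.3, formed with
$\lfloor r/4\rfloor$ blocks. It is defined over $\mathbf Z$ and has length $s$.
Write $S_j$ for the space of forms of degree $j$, and $x\cdot y=\sum x_iy_i$. We
look for $u=f+\alpha$ and $v=g+\beta$, and so we must solve
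\begin{equation}
L(\alpha,\beta)+\alpha\cdot\beta=w,\qquad\text{where}\quad
L(\alpha,\beta)=\alpha\cdot g+f\cdot\beta.\tag{5.1.1}
\end{equation}
Every monomial of degree at least $r+1$ is divisible by the square of a variable,
and these squares occur, up to sign, in $(f,g)$. Hence
$L\colon S_j^{2s}\to S_{j+2}$ has a linear right inverse $H$ for each $j\ge r-1$.
For $j\ge r-1$ define recursively
\begin{equation}
(\alpha^j,\beta^j)=H\Bigl(w_{j+2}-
\sum_{\substack{a+b=j+2\\a,b\ge r-1}}\alpha^a\cdot\beta^b\Bigr),\tag{5.1.2}
\end{equation}
where $w_{j+2}$ is the component of $w$ of degree $j+2$. Since $r-1\ge3$, only
indices $a,b<j$ occur on the right. The series $\alpha=\sum\alpha^j$ and
$\beta=\sum\beta^j$ satisfy (5.1.1) in each degree.

On the exterior algebra of $S^s$, the sum of exterior multiplication by $u$ and
contraction with $v$ is an odd operator with square $w$. Its two components form
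the required factorization.
\end{proof}

For comparison, the standard factorization obtained from $w=\sum t_iw_i$ has size
$2^{r-1}$. For an isolated singularity, the conjecture of Buchweitz, Greuel and
Schreyer \cite{BGS} predicts a lower bound of order $2^{r/2}$, and Theorem 5.1 is
consistent with it.

\end{document}
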